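\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\W{\mathbb W}
\def\d{\mathrm d}\def\e{\mathrm e}\def\nn{\nabla}\def\vv{\varepsilon}\def\si{\sigma}
\def\kk{\kappa}\def\la{\lambda}\def\<{\langle}\def\>{\rangle}
\def\PP{\mathscr P}\def\C{\mathscr C}\def\F{\mathscr F}\def\T{\mathscr T}
\def\I{\mathcal I}\def\K{\mathcal K}\def\V{\mathcal V}\def\A{\mathcal A}
\def\Ent{\mathrm{Ent}}\def\dv{\mathrm{div}}
\allowdisplaybreaks

\title{\bf Time-Uniform Derivative Estimates for SDEs with Microscopic Interaction and Applications to Large Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

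\begin{document}
\maketitle

\begin{abstract}
By exchanging the labels of neighbouring particles, we derive gradient estimates and a log-Harnack inequality for symmetric functions of locally interacting diffusions, with constants independent of time and of the number of particles. Both the drift and the noise depend on the configuration. The interaction is weak but of fixed strength, the forces obey the action--reaction law, and neither reversibility nor convexity is assumed. As applications, for $N$ particles in $\R^d$ interacting at the range $N^{-1/d}$, full large deviation principles are proved for the evolution of the empirical measure and for the steady state in a harmonic trap. The rate functions are those predicted by macroscopic fluctuation theory. For additive noise and isotropic forces the steady state has a local free energy, even when the forces have no potential. No formula for the invariant measures is needed.
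\end{abstract}

\section{Introduction}

The formula of Bismut \cite{Bis} and Elworthy--Li \cite{EL} expresses the gradient of a diffusion semigroup through a stochastic integral. Ren and Wang \cite{RW} extended it to the Lions derivative of the distribution dependent SDE
$$\d X_t=b_t(X_t,\mathscr L_{X_t})\d t+\si_t(X_t)\d W_t ,$$
and deduced estimates on the dependence of the solution on its initial law. Distribution dependent noise is treated in \cite{HW,MR}, and derivatives of the associated particle systems in \cite{Zh}. The estimates of \cite{RW} contain a factor $\e^{8Kt}$, where $K$ bounds the derivatives of the coefficients. Such a factor is usually removed by a dissipativity assumption.

The factor becomes a serious obstacle when the interaction is local. Following Oelschl\"ager \cite{Oe}, a system of $N$ particles interacts weakly, moderately or strongly according as the range of interaction is of order $1$, intermediate, or of the order $N^{-1/d}$ of the mean spacing. In the first two cases each particle averages over many neighbours, and the limit equation can be read off from the coefficients \cite{Oe,JM}. The large deviations in the weak case are due to Dawson and G\"artner \cite{DG}. In the strong case $K$ is of order $N^{2/d}$, neighbours stay correlated, and the macroscopic behaviour is determined by the stationary states of the microscopic dynamics.

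The standard theory of the strong case requires these states to be explicit Gibbs measures. This is so for the entropy method \cite{GPV}, for its application to Brownian particles with a pair potential \cite{Va,Uc}, and for the large deviation principles in \cite{KOV,QRV,BG,FG}. Laws of large numbers have also been derived from stability estimates \cite{Fr,FS,MeM}, and some are known without explicit stationary states, for instance for attractive systems \cite{BGRS} and for weakly coupled maps \cite{BK}. Macroscopic fluctuation theory \cite{MFT} predicts that the large deviations of a diffusive system, including those of its steady state, are determined by two transport coefficients. We know of no published proof of this prediction for a particle system that is not attractive and whose local stationary states are unknown. Our aim is to prove it for a class of such systems, in every dimension.

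To describe the model, for $x=(x_1,\dots,x_n)\in(\R^d)^n$ write $i\sim j$ if $|x_i-x_j|\le1$, and let
$$\eta_i(x)=\sum_{j\ne i}1_{\{|x_j-x_i|<1\}}\delta_{x_j-x_i}$$
be the neighbourhood seen from particle $i$. We denote by $\nn_i$ the gradient in $x_i$, and by $|\cdot|$ the Euclidean norm of vectors and tensors.

\begin{defn}
(1) A \emph{local observable} is a real or matrix valued family $f_i(x)=f(\eta_i(x))$, $1\le i\le n$, $n\ge1$, such that $f_i\in C_b^\infty((\R^d)^n)$ and
$$\|f\|:=\sup_{n,i,x}\Big\{|f_i|+\sum_j\big(|\nn_jf_i|+|\nn_if_j|\big)\Big\}<\infty .$$
(2) A \emph{local force} is an $\R^d$-valued family $k_{ij}(x)=k(x_j-x_i,\eta_i(x))$, $i\neq j$, of $C_b^\infty$ functions vanishing for $|x_i-x_j|\ge1$, such that, with $k_{ii}=0$,
$$\|k\|:=\sup_{n,i,x}\Big\{\sum_j\big(|k_{ij}|+|k_{ji}|\big)+\sum_{j,l}\big(|\nn_lk_{ij}|+|\nn_lk_{ji}|+|\nn_ik_{jl}|\big)\Big\}<\infty .$$
\end{defn}

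Particle $i$ pushes particle $j$ with the force $k_{ij}$ and receives the reaction, so its drift is $b_i=\sum_j(k_{ji}-k_{ij})$. Let $\si$ be a $d\times d$-matrix valued local observable, $a_i=\si_i\si_i^*$ and $\la\ge0$. With independent Brownian motions $W^i$, the microscopic system is
\begin{equation}\label{E1}
\d\xi^i_t=\{b_i(\xi_t)-\la\xi_t^i\}\d t+\si_i(\xi_t)\d W^i_t,\qquad 1\le i\le n .
\end{equation}
Taking $n=N=L^d$, replacing $\la$ by $\la L^{-2}$ and setting $X_t=L^{-1}\xi_{L^2t}$, we get the macroscopic system
\begin{equation}\label{E2}
\d X^i_t=\{Lb_i(LX_t)-\la X_t^i\}\d t+\si_i(LX_t)\d W^i_t,\qquad \mu_t^N:=\frac1N\sum_{i=1}^N\delta_{X_t^i}.
\end{equation}

The main idea is as follows. Let $G^i$ be the $i$-th gradient of the solution to the backward equation of \eqref{E1}. By translation invariance and the action--reaction law, all terms that can increase $\sum_i|G^i|^2$ involve the differences $G^i-G^j$ for $i\sim j$. If the test function is symmetric, exchanging the labels $i$ and $j$ turns $G^i$ into $G^j$. A short-time estimate of Bismut type shows that the dynamics forgets this exchange with a probability bounded below. Hence $G^i-G^j$ is controlled by the martingale parts of $G^i$ and $G^j$, which have the good sign, and no exponential factor appears. Time-uniform gradient estimates on configuration spaces were known under curvature conditions, for independent particles \cite{EH} and for one-dimensional logarithmic interaction \cite{Su}. Exchange symmetry is used in a different way in \cite{GS}, to improve a $\Gamma_2$ inequality.

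Section 2 states the results. Section 3 contains a weighted derivative estimate, the construction of the transport coefficients, local equilibrium under controls, and properties of the limit equation. The theorems are proved in Section 4.

\section{Main results}

Throughout the paper we assume the following.
\begin{enumerate}
\item[{\bf (H)}] $\vv:=\|\si-I\|+\|k\|\le\vv_0$, where $\vv_0>0$ is a small constant depending only on $d$.
\end{enumerate}

\paragraph{Example 2.1.} Let $d_i^{(m)}$ be the distance from $x_i$ to its $m$-th nearest neighbour, equal to $\infty$ if there is none. Let $\vartheta$ be smooth, with $\vartheta=0$ on $[0,\frac14]$ and $\vartheta=1$ on $[\frac12,\infty]$, and let $K$ be any smooth vector field supported in $\{|z|<\frac14\}$. Put
$$\si_i=\{1+c_1\vartheta(d_i^{(1)})\}I,\qquad k_{ij}=c_2\,\vartheta(d_i^{(m)})K(x_j-x_i).$$
For a.e. $x$, a particle is the $m$-th nearest neighbour of at most $C(d)m$ others, and a unit ball contains at most $C(d)m$ particles with $d_i^{(m)}>\frac14$. So both norms are finite as essential suprema. Mollifying in each $x_j$ with a radial kernel of radius less than $\frac14$ gives smooth rules with the same bounds, and {\bf (H)} holds for small $c_1,c_2$. For $d=2$, $c_1=0$ and $K(z)=\psi(|z|)(z+z^\perp)$, this is a chiral fluid with a non-conservative pair force, switched off in crowded regions.

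\subsection{Derivative estimates}

A function on $(\R^d)^n$ is called symmetric if it is invariant under permutations of the particles. Let $P_t$ be the semigroup of \eqref{E1}.

\begin{thm}\label{T1}
There exists $C=C(d)$ such that for all $n\ge1$, $\la\ge0$, $t>0$ and symmetric $F\in C_b^1((\R^d)^n)$,
\begin{equation}\label{G1}
|\nn P_tF|^2\le C\e^{-2\la t}P_t|\nn F|^2 .
\end{equation}
Consequently, for bounded measurable symmetric $F$,
\begin{align}
|\nn P_tF|^2&\le \frac{C\{P_tF^2-(P_tF)^2\}}{\int_0^t\e^{2\la s}\d s},\label{G2}\\
P_t\log F(y)&\le\log P_tF(x)+\frac{C|x-y|^2}{\int_0^t\e^{2\la s}\d s}\qquad\text{if }F\ge1.\label{G3}
\end{align}
\end{thm}

\paragraph{Remark 2.1.} (1) The three inequalities are invariant under diffusive scaling, so they hold for the semigroup $P_t^N$ of \eqref{E2} as well. If $F(x)=f(\mu)$ with $\mu=N^{-1}\sum_i\delta_{x_i}$, then $N|\nn F|^2$ is the squared $L^2(\mu)$-norm of the Lions derivative of $f$. Inequality \eqref{G2} says that the Bismut weight along $v$, once conditioned on the unlabelled configuration at time $t$, has second moment at most $C|v|^2/t$.

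(2) The proof for a given $n$ uses {\bf (H)} only at that $n$. Hence it covers the mean field approximations of
$$\d X_t=\{(K*\mathscr L_{X_t})(X_t)-\la X_t\}\d t+g\big((w*\mathscr L_{X_t})(X_t)\big)\d W_t ,$$
where $K,w$ are smooth and supported in the open unit ball, $K$ is odd, $g\in C_b^\infty$, and $K,w,g-I$ are small in $C^1_b$. The proof of \eqref{S1} below then gives $\W_2$-contraction at the rate $\la$, however small $\la$ is compared with the interaction.

\subsection{Large deviations}

Let $\PP$ be the set of probability measures on $\R^d$ with the weak topology, let $\PP_2$ consist of those with finite second moment, and let $\W_2$ be the Wasserstein distance. Put $\C_T=C([0,T];\PP)$ and write $\Ent(\cdot|\cdot)$ for relative entropy. For $\mu=\rho\,\d x\in\PP_2$ let
$$H(\mu)=\int\rho\log\rho,\qquad \I(\mu)=\int\frac{|\nn\rho|^2}\rho .$$
These functionals, and similar ones below, equal $\infty$ when $\mu$ has no density.

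For $q>0$ let $\xi^{q,R}$ solve \eqref{E1} with $\la=0$, starting from the points of $q^{-1/d}\mathbb Z^d\cap[-R,R]^d$. For a local observable $f$ define $\Phi_f(0)=0$ and, entrywise,
\begin{equation}\label{PHI}
\Phi_f(q)=\lim_{T\to\infty}\limsup_{R\to\infty}\frac1{T(2R)^d}\,\E\int_0^T\sum_if_i(\xi_t^{q,R})\d t .
\end{equation}
By Proposition \ref{P2} the limit exists and is Lipschitz in $q$. The \emph{pressure} $A$ and the \emph{mobility} $M$ are
$$A(q)=\frac q2I+\Phi_S(q),\quad M(q)=\Phi_a(q),\quad\text{where }\ S_i=\frac{a_i-I}2+\mathrm{sym}\sum_jk_{ij}\otimes(x_j-x_i).$$
The typical evolution of $\mu^N_t$ is given by
\begin{equation}\label{PDE}
\partial_t\rho=\nn^2:A(\rho)+\la\,\dv(x\rho).
\end{equation}
We write $P_t^*\nu$ for its solution starting from $\nu\in\PP_2$; see Proposition \ref{P4}.

A continuous $\PP$-valued path on a closed interval is \emph{admissible} if its second moments are bounded, and so are the integrals of $\I(\mu_t)$ over subintervals of length at most $1$. As in \cite{QRV}, this energy condition is part of the rate function. For an admissible path on $[0,T]$ with density $\rho$, let
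\begin{align*}
\A(\rho,j)&=\frac12\int_0^T\!\!\int\big|M(\rho)^{-1/2}\{j+\dv A(\rho)+\la x\rho\}\big|^2\d x\,\d t,\\
J_{[0,T]}(\mu)&=\inf\big\{\A(\rho,j):\ \partial_t\rho+\dv j=0\big\},
\end{align*}
where $j$ is integrable and vanishes on $\{\rho=0\}$. For other paths $J_{[0,T]}=\infty$. We use the same definition on any compact interval.

Recall that random variables $Y^N$ satisfy the large deviation principle (LDP) with speed $N$ and good rate function $\mathcal R$ if the sets $\{\mathcal R\le c\}$ are compact and, for closed $D$ and open $O$,
$$\limsup_{N\to\infty}\frac1N\log\P(Y^N\in D)\le-\inf_D\mathcal R,\qquad \liminf_{N\to\infty}\frac1N\log\P(Y^N\in O)\ge-\inf_O\mathcal R .$$

\begin{thm}\label{T2}
Let $d\ge1$, $\la\ge0$ and $T>0$. Let $X_0^1,\dots,X_0^N$ be independent with law $\nu=\e^{-v}\d x$, where $v$ is continuous and $c|x|^2-c^{-1}\le v(x)\le c^{-1}(1+|x|^2)$ for some $c>0$. Then $(\mu^N_t)_{t\in[0,T]}$ satisfies the LDP in $\C_T$ with speed $N$ and good rate function
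$$\Ent(\mu_0|\nu)+J_{[0,T]}(\mu).$$
\end{thm}

For $\la>0$, the elliptic system \eqref{E2} has a unique invariant probability measure $\pi^N$, which is symmetric.

\begin{thm}\label{T3}
Let $d\ge1$ and $\la>0$.
\begin{enumerate}
\item[$(1)$] $P_t^*$ has a unique fixed point $\mu_\infty\in\PP_2$. Under $\pi^N$, the empirical measure satisfies the LDP in $\PP$ with speed $N$ and good rate function
$$\V(\nu)=\inf\Big\{\sup_{T>0}J_{[-T,0]}(\mu):\ \mu\text{ admissible on }(-\infty,0],\ \mu_0=\nu,\ \lim_{t\to-\infty}\W_2(\mu_t,\mu_\infty)=0\Big\}.$$
\item[$(2)$] If $\si=I$ and $k$ is covariant under $SO(d)$, then $A(q)=\mathsf p(q)I$ for a scalar function $\mathsf p$, and $\V=\mathcal F-\mathcal F(\mu_\infty)$. Here $\mathcal F=\infty$ outside $\PP_2$, and on $\PP_2$
$$\mathcal F(\rho\,\d x)=\int\big\{\mathsf f(\rho)+\la|x|^2\rho\big\}\d x,\qquad \mathsf f(q)=2q\int_1^q\frac{\mathsf p(r)}{r^2}\d r .$$
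\end{enumerate}
\end{thm}

\paragraph{Remark 2.2.} In part (2), $q\mathsf f'-\mathsf f=2\mathsf p$. This is the equilibrium relation between free energy and pressure, although $\pi^N$ need not be reversible. The restrictions of the method are contained in {\bf (H)} and in the form of $b_i$: the interaction is small, the forces are reciprocal, and the total influence on a particle is bounded however many neighbours it has. In particular, untruncated sums of pair forces are not covered.

\section{Preparations}

We reduce $\vv_0$ finitely many times below, and assume from the start that $\frac12I\le a_i\le2I$. In Subsections 3.1--3.3 the constants $C$ depend only on $d$.

\subsection{Exchange of labels}

The first lemma is a standard semigroup interpolation; see \cite{RoW}.

\begin{lem}\label{L1}
Let $\mathscr A$ be $C_b^\infty((\R^d)^n)$ or the class of its symmetric elements. Suppose that $|\nn P_tF|^2\le c_tP_t|\nn F|^2$ on $\mathscr A$ for a continuous $c>0$, and put $\tau_t=\int_0^tc_s^{-1}\d s$. Then for $F\in\mathscr A$,
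$$|\nn P_tF|^2\le\frac2{\tau_t}\{P_tF^2-(P_tF)^2\},\qquad P_t\log F(y)\le\log P_tF(x)+\frac{|x-y|^2}{\tau_t}\quad(F\ge1).$$
\end{lem}

\begin{proof}
The first bound follows from $P_tF^2-(P_tF)^2\ge\frac12\int_0^tP_s|\nn P_{t-s}F|^2\d s$. For the second, let $x_s=x+(\tau_s/\tau_t)(y-x)$, $g_s=\log P_{t-s}F$ and $z_s=P_s|\nn g_s|^2(x_s)$. Then
$$\frac{\d}{\d s}P_sg_s(x_s)\le-\frac{z_s}4+|x_s'|\sqrt{c_sz_s}\le c_s|x'_s|^2,$$
and we integrate over $[0,t]$.
\end{proof}

\begin{lem}\label{L2}
Let $p_0=\e^{-4}/4$. Let $F\in C^1$ be symmetric, and let $\xi$ start from a point $x$ with $i\sim j$. If $c_i,c_j\in\R^d$ and $\gamma_i,\gamma_j\ge0$ satisfy
$$\P\big(|\nn_lF(\xi_1)-c_l|>\gamma_l\big)<p_0,\qquad l=i,j,$$
then $|c_i-c_j|\le\gamma_i+\gamma_j$.
\end{lem}

\begin{proof}
By Schur's test, $\sum_i(|\nn_vb_i|^2+|\nn_v\si_i|^2)\le C\vv^2|v|^2$. Hence $\E|\nn_v\xi_t|^2\le\e^t|v|^2$, and Lemma \ref{L1} applies to all $F\in C_b^\infty$ with $c_t=\e^t$. Let $x'$ be $x$ with $x_i$ and $x_j$ exchanged, and let $Q,Q'$ be the laws of $\xi_1$ started from $x,x'$. Since $|x-x'|^2\le2$ and $\tau_1\ge\frac12$, we get $\Ent(Q'|Q)\le4$. By the Bretagnolle--Huber inequality \cite{BH}, $Q\wedge Q'$ has mass at least $\frac12\e^{-\Ent(Q'|Q)}\ge2p_0$.

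By symmetry, the law of $\nn_iF$ under $Q'$ is the law of $\nn_jF$ under $Q$. So the sets $\{|\nn_iF-c_i|>\gamma_i\}$ and $\{|\nn_iF-c_j|>\gamma_j\}$ both have $Q\wedge Q'$-measure less than $p_0$. Some point lies in neither, and the triangle inequality at that point gives the claim.
\end{proof}

\subsection{A weighted derivative estimate}

Let $\kk(y)=\exp(-\sqrt{1+|y|^2})$ for $y\in\R^d$.

\begin{prp}\label{P1}
Let $\ell\in[1,\infty]$, $\omega=1/\kk(\cdot/\ell)$, and let $T\le\ell^2$ be finite. Let $F\in C_b^\infty$ be symmetric, $\varphi\in C_b^\infty(\R^d)$, and let $f$ be a real local observable with $\|f\|\le1$. Assume that $\la=0$ if $\ell<\infty$, and that $\varphi=0$ if $\ell=\infty$. Then $u_t:=P_tF+\int_0^tP_s\big(\sum_j\varphi(x_j)f_j\big)\d s$ satisfies
\begin{align*}
\sum_i\omega(x_i)|\nn_iu_T|^2\le{}& C\e^{-2\la T}P_T\Big(\sum_i\omega(x_i)|\nn_iF|^2\Big)\\
&+C\int_0^TP_s\Big(\sum_i\{\omega(\varphi^2+\ell^2|\nn\varphi|^2)\}(x_i)\Big)\d s,
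\end{align*}
where the last term is absent if $\ell=\infty$.
\end{prp}

\begin{proof}
For fixed $n$, the spatial derivatives of $u$ are bounded on $[0,T]$ and $\xi$ has Gaussian tails, so all expectations below are finite. We write $\omega_i=\omega(\xi^i_s)$, $\varphi_i=\varphi(\xi_s^i)$, and $\|v\|^2=\sum_i\omega_i|v^i|^2$ for a family $(v^i)$. Note that $\ell|\nn\omega|+\ell^2|\nn^2\omega|\le C\omega$, and that $\omega_i\le\e\,\omega_j$ if $i\sim j$.

(a) \emph{The equation for the gradient.} Let
$$G_s^i=\e^{-\la s}\nn_iu_{T-s}(\xi_s),\quad Z_s^{ij}=\e^{-\la s}\{(\nn_j\nn_iu_{T-s})\si_j\}(\xi_s),\quad |Z^i|^2=\sum_j|Z^{ij}|^2 .$$
We differentiate the backward equation, using
\begin{equation}\label{AR}
\sum_j\<b_j,v^j\>=\sum_{j,l}\<k_{jl},v^l-v^j\>,
\end{equation}
and apply It\^o's formula. This gives
\begin{equation}\label{BS}
\begin{split}
\d G^i&=-\Big\{\sum_jr^{ij}+f_i\nn\varphi(\xi^i)\Big\}\d s+\sum_jZ^{ij}\d W^j,\\
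r^{ij}&=\<\nn_i\si_j,Z^{jj}\>+\sum_l\<\nn_ik_{jl},G^l-G^j\>+\varphi_j\nn_if_j .
\end{split}
\end{equation}
By locality $r^{ij}=0$ unless $i\sim j$, and by translation invariance $\sum_ir^{ij}=0$.

In step (c) we construct adapted processes $\gamma^i\ge0$ such that
\begin{equation}\label{HJ}
|G^i-G^j|\le\gamma^i+\gamma^j\qquad\text{whenever } i\sim j .
\end{equation}
Given \eqref{HJ}, Schur's test and {\bf (H)} show that $\varrho^i:=\sum_j(|r^{ij}|+|r^{ji}|)$ satisfies
\begin{equation}\label{RHO}
\|\varrho\|\le C\vv(\|Z\|+\|\gamma\|)+C\|\varphi\| .
\end{equation}

(b) \emph{The energy inequality.} By \eqref{AR}, \eqref{BS} and $\sum_ir^{ij}=0$, the drift of $\|G\|^2$ is
\begin{align*}
&\|Z\|^2-2\sum_{i,j}\<\omega_iG^i-\omega_jG^j,r^{ij}\>+\sum_{i,j}\big\<k_{ij},\nn\omega(\xi^j)|G^j|^2-\nn\omega(\xi^i)|G^i|^2\big\>\\
&+\sum_i\Big\{\tfrac12|G^i|^2a_i:\nn^2\omega(\xi^i)+2\<G^i,Z^{ii}\si_i^*\nn\omega(\xi^i)\>-2\omega_if_i\<G^i,\nn\varphi(\xi^i)\>\Big\}.
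\end{align*}
Let $\bar\gamma^i=\gamma^i+|G^i|/\ell$. For $i\sim j$, \eqref{HJ} implies
\begin{align*}
|\omega_iG^i-\omega_jG^j|&\le C(\omega_i\bar\gamma^i+\omega_j\bar\gamma^j),\\
\big|\nn\omega(\xi^j)|G^j|^2-\nn\omega(\xi^i)|G^i|^2\big|&\le C(\omega_i|\bar\gamma^i|^2+\omega_j|\bar\gamma^j|^2).
\end{align*}
Hence the drift differs from $\|Z\|^2$ by at most
$$C\|\bar\gamma\|\|\varrho\|+C\vv\|\bar\gamma\|^2+C\ell^{-1}\|G\|\big(\ell^{-1}\|G\|+\|Z\|+\ell\|\nn\varphi\|\big).$$
Let $e,z,g,m$ be the expectations of $\|G\|^2$, $\|Z\|^2$, $\|\gamma\|^2$ and $\|\varphi\|^2+\ell^2\|\nn\varphi\|^2$. By \eqref{RHO} and Young's inequality, for $\delta\in[\vv,1]$ and $t\le T$,
\begin{equation}\label{EN}
e(t)+\frac12\int_t^Tz\le e(T)+C\delta\int_t^Tg+\frac C\delta\int_t^T(\ell^{-2}e+m).
\end{equation}

(c) \emph{Choice of $\gamma$.} For $s>T-1$ take $\gamma_s^i=|G_s^i|$. Now let $s\le T-1$. If $\ell=\infty$, put $\zeta_i=s+1$. Otherwise let $\zeta_i$ be the minimum of $s+1$ and the first time after $s$ at which $|\xi^i-\xi^i_s|=R$. In this case the coefficients of $\xi^i$ are bounded, so we can fix $R=R(d)$ with $\P(\zeta_i<s+1|\F_s)\le p_0/4$. Define
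$$|\gamma^i_s|^2=\frac2{p_0}\E\big(|G^i_{\zeta_i}-G^i_s|^2\big|\F_s\big).$$
Then $\P(|G_{s+1}^i-G_s^i|>\gamma_s^i|\F_s)\le\frac34p_0$. So \eqref{HJ} follows from the Markov property and Lemma \ref{L2}, applied to the symmetric function $\e^{-\la(s+1)}u_{T-s-1}$.

For $r\in[s,\zeta_i]$ we have $\omega(\xi_s^i)\le C\omega(\xi_r^i)$. Thus \eqref{BS} and \eqref{RHO} give $g(s)\le C\int_s^{s+1}(z+\vv^2g+m)$ for $s\le T-1$. Integrating in $s$ and absorbing the term with $\vv^2$, we obtain
$$\int_t^Tg\le C\int_t^T\big(z+m+1_{[T-1,T]}e\big).$$
We insert this in \eqref{EN}, with $\delta=\delta(d)$ small and $\vv_0\le\delta$. The terms with $z$ are absorbed, and
$$e(t)\le e(T)+C\int_t^T\big\{(\ell^{-2}+1_{[T-1,T]})e+m\big\}.$$
Since $T\le\ell^2$, Gronwall's lemma yields $e(0)\le Ce(T)+C\int_0^Tm$, which is the assertion.
\end{proof}

\subsection{Transport coefficients}

For $L\ge1$, any number of particles, and adapted square integrable controls $u^i$, consider
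\begin{equation}\label{E3}
\d X^i_t=\{Lb_i(LX_t)+u_t^i\}\d t+\si_i(LX_t)\d W^i_t .
\end{equation}
Let $\mu_t,\ m_t^f,\ \mathbf u_t$ and $e_t$ be the measures $L^{-d}\sum_ic_i\delta_{X_t^i}$ with $c_i=1,\ f_i(LX_t),\ u_t^i$ and $|u_t^i|^2$ respectively. Let $\mathscr N_L$ be the set of finite sums $L^{-d}\sum_i\delta_{x_i}$. By \eqref{AR} and It\^o's formula,
\begin{equation}\label{ITO}
\d\mu_t(\psi)=\big\{\tfrac12\mu_t(\Delta\psi)+\hat m_t(\nn^2\psi)+\mathbf u_t(\nn\psi)\big\}\d t+L^{-d}\sum_i\<\si_i^*\nn\psi(X_t^i),\d W_t^i\>.
\end{equation}
Here $\hat m_t$ is obtained from $m_t^S$ by spreading the contribution of $k_{ij}$ uniformly over the segment $[X_t^i,X_t^j]$, which has length at most $1/L$. Note that $\|S\|\le C\vv$.

Let $\T$ be the set of Lipschitz functions $\psi$ with $|\psi|\le\kk$ and $|\nn\psi|\le\kk$, and put $\|\nu\|_*=\sup_{\psi\in\T}\nu(\psi)$. Let $\Gamma_r$ be the centred Gaussian density with covariance $r^2I$. For $\delta\le1$ we have $\Gamma_\delta\in C\delta^{-d-1}\T$. Also $|\psi-\Gamma_\delta*\psi|\le C\delta\kk$ for $\psi\in\T$, so that
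\begin{equation}\label{NS}
\|\nu\|_*\le C\delta|\nu|(\kk)+\int\kk\,|\Gamma_\delta*\nu| .
\end{equation}

\begin{lem}\label{L3}
Let $\psi,\varphi\in\T\cap C_b^\infty$, $\|f\|\le1$ and $t\le1$. Let $Y=\mu_t(\psi)+\int_0^tm_s^f(\varphi)\d s$, and let $V_t(\mu)$ be the expectation of $Y$ when $u=0$ and $\mu_0=\mu=L^{-d}\sum_i\delta_{x_i}$. Then:
\begin{enumerate}
\item[$(1)$] $|V_t(\mu)|\le C\mu(\kk)$ and $|\nn_vV_t(\mu)|^2\le C\mu(\kk)L^{-d}\sum_i\kk(x_i)|v_i|^2$.
\item[$(2)$] $|V_t(\mu)-V_t(\nu)|^2\le C(\mu+\nu)(\kk)\,\|\mu-\nu\|_*$ for $\mu,\nu\in\mathscr N_L$.
\item[$(3)$] For any control and any initial value,
$$|Y-V_t(\mu_0)|\le C\int_0^t\sqrt{\mu_s(\kk)e_s(\kk)}\,\d s+|\mathcal M|,\quad\text{where }\ \E\mathcal M^2\le CL^{-d}\,\E\int_0^t\mu_s(\kk)\d s .$$
\end{enumerate}
\end{lem}

\begin{proof}
For $u=0$, \eqref{ITO} gives $\E\mu_s(\kk)\le C\mu_0(\kk)$ for $s\le1$, and hence the first bound in (1). We apply Proposition \ref{P1} with $\ell=L$, $T=tL^2$, $F=L^{-d}\sum_i\psi(x_i/L)$, and with $L^{-d-2}\varphi(\cdot/L)$ in place of $\varphi$. In the variables of \eqref{E3} it reads
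$$\sum_i\kk(x_i)^{-1}|\nn_iV_t|^2\le CL^{-d}\mu(\kk).$$
This proves (1). It also proves (3), because $Y-V_t(\mu_0)=\sum_i\int_0^t\<\nn_iV_{t-s},u^i_s\d s+\si_i\d W_s^i\>$.

For (2), give $\R^d\cup\{\infty\}$ the metric $\mathbf d(x,y)=\sup_{\psi\in\T}|\psi(x)-\psi(y)|$, where $\psi(\infty)=\kk(\infty)=0$. The $1$-Lipschitz functions vanishing at $\infty$ are exactly the elements of $\T$. Testing with $\e^{-1}\kk(x)(1-|\cdot-x|)^+$ shows that $\mathbf d(x,y)\ge\e^{-1}\kk(x)(1\wedge|x-y|)$, where $|x-\infty|=\infty$. Add particles at $\infty$ so that $\mu$ and $\nu$ have equal mass. By Kantorovich duality and Birkhoff's theorem there is a matching $(x_i,y_i)$ with
\begin{equation}\label{MT}
L^{-d}\sum_i\{\kk(x_i)+\kk(y_i)\}(1\wedge|x_i-y_i|)\le C\|\mu-\nu\|_* .
\end{equation}
Let $\mu',\nu'$ consist of the pairs with $|x_i-y_i|\le1$. Moving these particles along segments, (1) and \eqref{MT} bound $|V_t(\mu')-V_t(\nu')|$ as required.

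Next, move the particles of $\mu-\mu'$ radially outwards at unit speed. After time $s$ their weights are at most $\e^{1-s}\kk(x_i)$. So by (1) the total change of $V_t$ is at most $C\{\mu(\kk)\,(\mu-\mu')(\kk)\}^{1/2}$, and $(\mu-\mu')(\kk)\le C\|\mu-\nu\|_*$ by \eqref{MT}. As $s\to\infty$ the value tends to $V_t(\mu')$. Indeed, the coefficients are bounded, so with probability tending to one the receding particles stay away from the others and from any fixed ball up to time $1$. The same argument applies to $\nu-\nu'$.
\end{proof}

Let $U_L(\mu)=\E\int_0^1m_t^f(\Gamma_1)\d t$ for $u=0$ and $\mu_0=\mu\in\mathscr N_L$. We identify a constant $q$ with the measure $q\,\d x$.

\begin{prp}\label{P2}
The limit \eqref{PHI} exists. It is linear in $f$ and nonnegative for $f\ge0$, $\Phi_1(q)=q$, and $|\Phi_f(q)-\Phi_f(q')|\le C\|f\||q-q'|$. Moreover, there exists $\beta=\beta(d)\in(0,1)$ such that for $\|f\|\le1$, $q\ge0$, $\mu\in\mathscr N_L$ and $D=\|\mu-q\|_*$,
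\begin{equation}\label{LE}
|U_L(\mu)-\Phi_f(q)|\le C\big(D+\sqrt{qD}+q^{1-\beta}L^{-d\beta}\big).
\end{equation}
\end{prp}

\begin{proof}
Let $\|f\|\le1$ and $h:=(qL^d)^{-1/d}\le1$. Put $\Lambda=L^{-d}\sum_{y\in h\mathbb Z^d}\delta_y$, and let $\tau_z$ translate measures by $-z$. Then $\|\tau_z\Lambda-q\|_*\le Cqh$ for all $z$.

(a) By Lemma \ref{L3}(2), the functions $V_t$ and $U_L$ extend to $\Lambda$ as limits over finite subsets of the lattice. Put $u_L(q)=U_L(\Lambda)$. The same lemma gives
\begin{equation}\label{A1}
|U_L(\mu)-u_L(q)|\le C\big(D+\sqrt{qD}+q\sqrt h\big).
\end{equation}
We dilate the truncated lattices, that is, we take $v_i=x_i$ in Lemma \ref{L3}(1). This bounds the derivative of $U_L$ in $\log h$ by $Cq$. Hence $u_L$ is $C$-Lipschitz on $[L^{-d},\infty)$.

(b) \emph{The lattice stays flat.} Let $Q$ be a large centred cube, $\mu_0=\Lambda|_Q$, $u=0$ and $s\le1$. Write $[g]=\limsup_{Q\uparrow\R^d}|Q|^{-1}\int_Qg(z)\d z$, where $g$ may depend on $Q$. Since $\kk$ decays exponentially,
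\begin{equation}\label{A2}
\int_{Q^c}\tau_z\mu_0(\kk)\d z+\int_Q\tau_z(\Lambda-\mu_0)(\kk)\d z=o(|Q|).
\end{equation}
Take $\psi\in\T\cap C_b^\infty$ and $\varphi=0$ in Lemma \ref{L3}. Part (2) and \eqref{A2} give $[|V_s(\tau_z\mu_0)-V_s(\Lambda)|]\le Cq\sqrt h$. By translation invariance, $\int_{\R^d}V_s(\tau_z\mu_0)\d z=\mu_0(\R^d)\int\psi$. With part (1) and \eqref{A2}, it follows that $|V_s(\Lambda)-q\int\psi|\le Cq\sqrt h$. By part (3), the variance of $\tau_z\mu_s(\psi)$ is at most $CqL^{-d}=Cq^2h^d$. Therefore
$$\Big[\E\Big|\tau_z\mu_s(\psi)-q\int\psi\Big|\Big]\le Cq\sqrt h .$$
The expectation is bounded uniformly in $z$ and $Q$, so the bound persists when $z$ is replaced by $z+y$ and we integrate against $\kk(y)\d y$. Taking $\psi$ proportional to $\Gamma_\delta$ and using \eqref{NS}, we get
\begin{equation}\label{A3}
\big[\E\|\tau_z\mu_s-q\|_*\big]\le Cq(\delta+\delta^{-d-1}\sqrt h)\le Cqh^{2\alpha},\qquad \alpha:=\frac1{4d+8},\quad\delta:=h^{2\alpha}.
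\end{equation}

(c) \emph{Approximate additivity.} Let $I_R(T)=(2R)^{-d}\E\int_0^T\sum_if_i(\xi_t^{q,R})\d t$. These functions are equi-Lipschitz for large $R$. Let $I_\infty$ be any locally uniform limit along a sequence $R\to\infty$; it is $q$-Lipschitz. For $T=L^2$, $T'=sT$ and $Q=[-R/L,R/L]^d$, the Markov property gives
$$\frac{I_R(T'+T)-I_R(T')}T=\frac1{|Q|}\int_{\R^d}\E U_L(\tau_z\mu_s)\d z .$$
By \eqref{A1}--\eqref{A3} and Jensen's inequality, $|I_\infty(T'+T)-I_\infty(T')-Tu_L(q)|\le CqTh^\alpha$. Comparing with the case $T'=0$, we find
$$|I_\infty(T'+T)-I_\infty(T')-I_\infty(T)|\le CqTh^\alpha,\qquad 0\le T'\le T,\quad h=q^{-1/d}T^{-1/2}\le 1 .$$
Hence $2^{-l}I_\infty(2^lT)$ converges as $l\to\infty$, and for $h\le1$ the limit is within $CqTh^\alpha$ of $I_\infty(T)$. The limit is additive and Lipschitz in $T$, so it equals $\Phi T$ for a constant $\Phi$. Thus
$$|I_\infty(T)/T-\Phi|+|u_L(q)-\Phi|\le Cqh^\alpha .$$
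In particular $\Phi=\lim_Lu_L(q)$ does not depend on the sequence of $R$, and \eqref{PHI} holds with $\Phi_f(q)=\Phi$. Linearity, positivity, $\Phi_1(q)=q$ and $|\Phi_f(q)|\le q$ are inherited from $I_R$, and the Lipschitz bound from $u_L$. Finally, \eqref{A1} gives \eqref{LE} with $\beta=\alpha/d$ when $qL^d\ge1$. When $qL^d<1$, \eqref{LE} follows from $|U_L(\mu)|\le C(D+q)$.
\end{proof}

Consequently $\Phi_S$ is $C\vv$-Lipschitz, and
\begin{equation}\label{EL}
\tfrac q2I\le M(q)\le2qI,\qquad \tfrac14I\le A'(q)\le I\quad\text{a.e.}
\end{equation}

\subsection{Local equilibrium under controls}

From now on there are $N=L^d$ particles, and limits in $N$ may be taken along subsequences. Constants may depend on $T$, on $\la$ and on the assumed bounds. The exceptions are the constants multiplying $\vv$ and those taken from Proposition \ref{P1}, which still depend only on $d$.

Fix $1<p<p_1<\frac{d+2}{d+1}$. Let $\kk_\theta$ be the probability density proportional to $\kk(\cdot/\theta)$. We use the parabolic Calder\'on--Zygmund theorem \cite{Kr}: for $1<s<\infty$, the operator
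$$(\K h)_t=\int_0^t\nn^2:\e^{(t-r)\Delta/2}h_r\,\d r$$
is bounded on $L^s([0,T]\times\R^d)$, with norm depending only on $d$ and $s$. It is then also bounded on the Banach lattices $L^s+L^2$.

\begin{prp}\label{P3}
Let $X$ solve \eqref{E3}, possibly with the additional drift $-\la X^i$, and assume that
$$\sup_N\E\Big[\mu_0^N(|\cdot|^2)+\int_0^Te_t(\R^d)\d t\Big]<\infty .$$
Then $\sup_N\E\sup_{t\le T}\mu_t^N(|\cdot|^2)<\infty$, and $\mu^N$ is tight in $\C_T$. If $\mu^N\to\mu$ in law, then a.s. $\mu$ has a density $\rho\in L^p([0,T]\times\R^d)$. Moreover, for local observables $f$ and $\varphi\in C_c([0,T]\times\R^d)$,
\begin{equation}\label{REP}
\int_0^Tm_t^f(\varphi_t)\d t\to\int_0^T\!\!\int\varphi\,\Phi_f(\rho)\,\d x\,\d t
\end{equation}
in law, jointly with $\mu^N$ and for any finite family of pairs $(f,\varphi)$.
\end{prp}

\begin{proof}
The moment bound follows from \eqref{ITO} with $\psi=|\cdot|^2$, where the drift $-\la X^i$ has the good sign. After that, this drift can be included in $u^i$. The moment bound and \eqref{ITO} for $\psi\in C_c^\infty$ give tightness. Below, $\|\cdot\|_s$ is the norm of $L^s(\Omega\times[0,T]\times\R^d)$, $\rho^r=\Gamma_r*\mu^N$, and $f$ is normalized by $\|f\|\le1$.

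(a) \emph{An a priori bound.} For $r\ge1/L$, the mild form of \eqref{ITO} is
\begin{equation}\label{MILD}
\rho^r=\Gamma_r*g+\K(\Gamma_r*\hat m)+Z^r,\qquad g_t=\e^{t\Delta/2}\mu_0^N-\int_0^t\dv\,\e^{(t-s)\Delta/2}\mathbf u_s\,\d s,
\end{equation}
where the stochastic integral $Z^r$ satisfies
$$\|Z^r\|_2^2\le\frac CN\int_0^\infty(s+r^2)^{-1-d/2}\d s\le C(rL)^{-d}.$$
The heat kernel and its gradient belong to $L^s([0,T]\times\R^d)$ for $s\le p_1$, and the total variation of $\mathbf u_t\d t$ is bounded in $L^2(\P)$. Hence
$$\|g\|_{p_1}\le C,\qquad\|g(\cdot+y)-g\|_p\le\varpi(y),$$
where $\varpi$ is bounded, independent of $N$, and tends to $0$ as $y\to0$. Furthermore,
\begin{equation}\label{MH}
|\Gamma_r*\hat m|\le C\vv\rho^{2r},\qquad|\Gamma_r*(\hat m-m^S)|\le C(rL)^{-1}\rho^{2r},\qquad\rho^{2r}=\Gamma_{\sqrt3r}*\rho^r .
\end{equation}
The norm of $\rho^r$ in $L^{p_1}+L^2$ is finite, so for small $\vv$ it is bounded by \eqref{MILD} and \eqref{MH}. If $\rho^r=h_1+h_2$, then $(\rho^r)^{p_1}\le\rho^r+C|h_1|^{p_1}+Ch_2^2$. Since $\|\rho^r\|_1=T$, we conclude that
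\begin{equation}\label{LP}
\|\rho^r\|_s\le C,\qquad 1\le s\le p_1,\quad r\ge1/L .
\end{equation}
By Fatou's lemma, $\mu$ has a density $\rho$ with $\|\rho\|_p\le C$.

(b) \emph{A scale at which the density is flat.} Take integers $m=m_N\to\infty$ with $m^{2m}\le L^{1/4}$. The norm $\|\rho^r\|_p$ is bounded and non-increasing along $r=m^{2l}L^{-1/2}$, $0\le l\le m$. So there is $r=r_N$ with $r/m\ge L^{-1/2}$, $mr\le L^{-1/4}$ and $\|\rho^{r/m}\|_p-\|\rho^{mr}\|_p\to0$. We claim that
\begin{equation}\label{FL}
\|\rho^{r/m}-\rho^{mr}\|_p\to0 .
\end{equation}
Let $G$ be the Gaussian density with $G*G*\Gamma_{r/m}=\Gamma_{mr}$. Add a variable $y$ with law $G$, and put $h_1(z,y)=\rho^{r/m}(z+y)$ and $h_2(z,y)=G*\rho^{r/m}(z)$. Then $h_2$ is the mean of $h_1$ in $y$, so
$$\|\rho^{mr}\|_p\le\|h_2\|_p\le\|\tfrac12(h_1+h_2)\|_p\le\|h_1\|_p=\|\rho^{r/m}\|_p .$$
By uniform convexity of $L^p$, $\|h_1-h_2\|_p\to0$. This proves \eqref{FL}, since $(\rho^{r/m}-\rho^{mr})(z)=\int(h_1-h_2)(z-y,y)G(y)\d y$.

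(c) \emph{Replacement at the scale $r$.} We extend all processes by zero to negative times, and put
$$\overline h_t=r^{-2}\int_{t-r^2}^th_s\d s,\qquad Y^f=\overline{\Gamma_r*m^f},\qquad q_t=\rho^{mr}_{t-r^2}.$$
We show that
\begin{equation}\label{RP}
\|Y^f-\Phi_f(q)\|_p\to0 .
\end{equation}
By \eqref{LP} the difference is bounded in $L^1\cap L^{p_1}$. So it suffices to prove convergence in measure on $\Omega\times[0,T]\times\R^d$. The times $t<r^2$ contribute at most $r^2$ to the $L^1$-norm.

For $t\ge r^2$ and $z\in\R^d$, the process $s\mapsto r^{-1}(X^i_{t-r^2+r^2s}-z)$ solves \eqref{E3} with $rL$ in place of $L$ and with the control $ru$. Let $\mu^{t,z}\in\mathscr N_{rL}$ be its initial measure. Lemma \ref{L3}(3) gives
$$|Y_t^f(z)-U_{rL}(\mu^{t,z})|\le Cr\,\overline{\kk_r*(\mu^N+e)}_t(z)+|\mathcal M_t(z)| .$$
The first term on the right is $O(r)$ in $L^1$, and $\|\mathcal M\|_2^2\le C(rL)^{-d}$. Next, by \eqref{NS} with $\delta=1/m$, the quantity $D_t(z)=\|\mu^{t,z}-q_t(z)\|_*$ is at most
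$$\frac Cm\big\{\kk_r*\mu_{t-r^2}^N(z)+q_t(z)\big\}+\int\kk(y)\big|\rho^{r/m}_{t-r^2}(z+ry)-\rho^{mr}_{t-r^2}(z)\big|\d y .$$
The first term tends to $0$ in $L^1$. The second tends to $0$ in $L^p$, by \eqref{FL} and $r\|\nn\rho^{mr}\|_p\le C\|\rho^r\|_p/m$. Thus $D\to0$ in measure, and so does $qD$, because $\|q\|_1\le T$. Also $q^{1-\beta}(rL)^{-d\beta}\to0$ in $L^{1/(1-\beta)}$. Now \eqref{RP} follows from \eqref{LE}.

(d) \emph{From the scale $r$ to macroscopic scales.} Time averaging commutes with $\K$. We average \eqref{MILD} and use \eqref{MH}, together with \eqref{RP} for $1$ and for the entries of $S$. This gives
$$q=\overline{\Gamma_r*g}+\K\Phi_S(q)+o(1)\qquad\text{in }L^p+L^2 .$$
For small $\vv$, the map $q\mapsto\K\Phi_S(q)$ is $\frac12$-Lipschitz in this space, and it commutes with spatial translations. Hence $\|q(\cdot+y)-q\|_{L^p+L^2}\le2\varpi(y)+o(1)$ uniformly in $y$, and so
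$$\lim_{\theta\downarrow0}\limsup_{N\to\infty}\|q-\Gamma_\theta*q\|_{L^p+L^2}=0 .$$
For fixed $\theta$ we have $\Gamma_\theta*\Gamma_{mr}\to\Gamma_\theta$ in $L^1$. Since $\varphi$ is uniformly continuous and $\Phi_f$ is Lipschitz, \eqref{RP} then yields
$$\lim_{\theta\downarrow0}\limsup_{N\to\infty}\E\Big|\int_0^Tm_t^f(\varphi_t)\d t-\int_0^T\!\!\int\varphi\,\Phi_f(\Gamma_\theta*\mu_t^N)\,\d x\,\d t\Big|=0 .$$
The last integral is a continuous function of $\mu^N\in\C_T$, and $\Gamma_\theta*\rho\to\rho$ in $L^p$. This proves \eqref{REP}.
\end{proof}

\subsection{The limit equation}

Consider the equation
\begin{equation}\label{SK}
\partial_t\rho=\nn^2:A(\rho)-\dv\{\rho B+M(\rho)w\}
\end{equation}
in two cases: (A) $B(x)$ and $w(t,x)$ are bounded and measurable; (B) $B=-\la x$ and $w=0$. A solution is a path in $\C_T$ with density in $L^p([0,T]\times\R^d)$ which satisfies \eqref{SK} in distributions. We say that random measures $\nu^N$ converge \emph{strongly} to $\nu$ if $\E\W_2(\nu^N,\nu)^2\to0$.

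\begin{prp}\label{P4}
\begin{enumerate}
\item[$(1)$] A solution is determined by its initial value. In case {\rm(A)}, solutions $\rho,\rho'$ for $w,w'$, with the same $B$ and the same initial value, satisfy $\|\rho-\rho'\|_p\le C\|\rho(w-w')\|_p$. Here $C$ depends on the suprema of $|B|$ and $|w'|$.
\item[$(2)$] Assume {\rm(B)}, or {\rm(A)} with $B,w\in C_c$. Let $X$ solve \eqref{E3} with $u^i=B(X^i)+a_iw(t,X^i)$. If $\mu_0^N\to\nu$ in probability and $\sup_N\E\mu_0^N(|\cdot|^2)<\infty$, then $\mu^N$ converges in probability to a solution starting from $\nu$. If $\mu_0^N$ converges strongly, so does each $\mu_t^N$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) In case (A), Duhamel's formula gives
$$\rho-\rho'=\K\{\Phi_S(\rho)-\Phi_S(\rho')\}-\int_0^\cdot\dv\,\e^{(\cdot-s)\Delta/2}\big\{(\rho-\rho')B+M(\rho)w-M(\rho')w'\big\}_s\d s .$$
The first term has $L^p$-norm at most $\frac12\|\rho-\rho'\|_p$. The integral operator in the second term has norm at most $C\sqrt\tau$ on time intervals of length $\tau$. The estimate follows by induction over short intervals.

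In case (B), put $\hat\rho_s(y)=\e^{-d\la t}\rho_t(\e^{-\la t}y)$ with $\d s=\e^{2\la t}\d t$. Then
\begin{equation}\label{SS}
\partial_s\hat\rho=\tfrac12\Delta\hat\rho+\nn^2:\{\e^{-d\la t}\Phi_S(\e^{d\la t}\hat\rho)\}.
\end{equation}
The nonlinearity has the same Lipschitz constant as $\Phi_S$, so uniqueness follows as before.

(2) By Proposition \ref{P3} and \eqref{ITO}, every limit in law is a solution, so (1) gives the convergence. Let $\psi$ be smooth, radial and non-decreasing, with $\psi=0$ for $|x|\le1$ and $\psi=|x|^2$ for $|x|\ge2$. For $\psi_R=R^2\psi(\cdot/R)$ and $R\ge2$, \eqref{ITO} and the moment bound give
\begin{equation}\label{TAIL}
\E\mu_t^N(\psi_R)\le\E\mu_0^N(\psi_R)+C/R .
\end{equation}
In case (A), $C$ depends on $B,w$ only through their suprema. This uniform integrability implies the last assertion.
\end{proof}

Case (B) defines the semigroup $P_t^*$ of \eqref{PDE} on $\PP_2$, and $(P_t^*\nu)(|\cdot|^2)\le\nu(|\cdot|^2)+Ct$. We recall two inequalities on $\PP_2$. The first is the HWI inequality \cite{OV,AGS}. The second holds for weakly continuous solutions of $\partial_t\rho+\dv j=0$ \cite[Chapter 8]{AGS}:
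\begin{equation}\label{HWI}
H(\nu)\le H(\nu')+\W_2(\nu,\nu')\sqrt{\I(\nu)},\qquad \W_2(\rho_s,\rho_t)^2\le(t-s)\int_s^t\!\!\int\frac{|j|^2}\rho .
\end{equation}

\begin{lem}\label{L4}
For $\nu,\nu'\in\PP_2$ and $t\ge0$,
\begin{equation}\label{S1}
\W_2(P_t^*\nu,P_t^*\nu')\le C(d)\,\e^{-\la t}\W_2(\nu,\nu').
\end{equation}
If $\nu\in\PP_2$ has a bounded density, then for $0\le s\le t$ and $\tau\le1$,
\begin{align}
H(P_t^*\nu)+\frac14\int_s^t\I(P_r^*\nu)\d r&\le H(P_s^*\nu)+d\la(t-s),\label{S2}\\
\W_2(P_\tau^*\nu,\nu)^2&\le C\tau^2\{1+\I(\nu)+\nu(|\cdot|^2)\}.\label{S3}
\end{align}
\end{lem}

\begin{proof}
Let $\W_2^R$ be the Wasserstein distance for the metric $|x-y|\wedge R$. It metrizes $\PP$ and increases to $\W_2$ as $R\uparrow\infty$. For $\nu''\in\PP$, regard $F=\W_2^R(\cdot,\nu'')$ as a function of $N$ particles through their empirical measure. It is bounded, symmetric and $N^{-1/2}$-Lipschitz. By mollification, scaling and Proposition \ref{P1} with $\ell=\infty$,
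\begin{equation}\label{LIP}
|\nn P_t^NF|\le C\e^{-\la t}N^{-1/2}.
\end{equation}
Sample $(x_i,y_i)$ independently from an optimal coupling of $\nu$ and $\nu'$. Proposition \ref{P4} and \eqref{LIP} give $|F(P_t^*\nu)-F(P_t^*\nu')|\le C\e^{-\la t}\W_2(\nu,\nu')$. Taking $\nu''=P_t^*\nu'$ and $R\uparrow\infty$ proves \eqref{S1}.

If $\nu$ has a bounded density, the mild form of \eqref{SS} is a contraction in $L^p\cap L^2$, so $\hat\rho\in L^2$. Comparing $\hat\rho$ with its translates gives $\|\nn\hat\rho\|_2\le C\|\nn\e^{s\Delta/2}\nu\|_2<\infty$. Thus $\hat\rho$ is an energy solution of an equation in divergence form, whose matrix is at least $\frac14I$ by \eqref{EL}. We test with $\log(1+\hat\rho/\delta)$, use conservation of mass, and let $\delta\downarrow0$ by monotone convergence. In the original variables the result is \eqref{S2}.

Finally, let $D=\W_2(P_\tau^*\nu,\nu)$ and $c=1+\nu(|\cdot|^2)$. By \eqref{HWI} and \eqref{S2},
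$$D^2\le C\tau\{H(\nu)-H(P_\tau^*\nu)+c\tau\}\le C\tau\{D\sqrt{\I(\nu)}+c\tau\},$$
which implies \eqref{S3}.
\end{proof}

The next lemma replaces the energy estimate that is usually obtained from an explicit invariant measure.

\begin{lem}\label{L5}
Let $\mu\in\C_T$ have second moments at most $K$, let $\|g\|_{L^2(0,T)}\le K$, and suppose that
$$\W_2(\mu_t,P_{t-s}^*\mu_s)\le\int_s^tg_r\d r,\qquad s<t\ \text{ in }[0,T]\cap T\Q .$$
Then $\int_0^Tt^2\I(\mu_t)\d t\le C(d,\la,K,T)$. If $H(\mu_0)<\infty$, then also $\int_0^T\I(\mu_t)\d t<\infty$.
\end{lem}

\begin{proof}
Let $\tau=T/n\le1$, $\nu_l=\Gamma_\tau*\mu_{l\tau}$ and $d_l=\W_2(P_\tau^*\nu_l,\nu_{l+1})$. By \eqref{S1} and the assumption, $\sum_{l<n}d_l^2/\tau\le C$. Define
$$h_l=C_0+\int_0^\tau\frac{2s}{\tau^2}H(P_s^*\nu_l)\d s,\qquad D_l=\int_0^\tau\frac{s^2}{\tau^2}\I(P_s^*\nu_l)\d s .$$
For $s\le\tau$, \eqref{HWI}, \eqref{S1} and \eqref{S2} give
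\begin{align*}
H(P_s^*\nu_{l+1})&\le H(P_{s+\tau}^*\nu_l)+Cd_l\sqrt{\I(P_s^*\nu_{l+1})},\\
H(P_{s+\tau}^*\nu_l)&\le H(P_s^*\nu_l)-\frac14\int_s^\tau\I(P_r^*\nu_l)\d r+C\tau .
\end{align*}
We integrate against $2s\tau^{-2}\d s$. Since $H$ is bounded below in terms of the second moment, the second line shows that $y_l:=h_l-D_l/8\ge0$ if $C_0$ is large. The two lines together give $h_{l+1}\le h_l-\frac14D_l+Cd_l\sqrt{D_{l+1}/\tau}+C\tau$, and therefore
\begin{equation}\label{REC}
y_{l+1}\le y_l-\tfrac18D_l+C(\tau+d_l^2/\tau).
\end{equation}
Summing, we get $\sum_{l<n}D_l\le8H(\mu_0)+C$.

Comparison with the standard Gaussian law in \eqref{HWI} gives $y_l\le C+C\sqrt{D_l/\tau}$. Multiplying \eqref{REC} by $t_l^2$, where $t_l=(l+1)\tau$, and summing, we obtain
$$\sum_{l<n}t_l^2D_l\le C+C\sum_{l<n}\tau t_ly_l\le C+C\Big(\sum_{l<n}t_l^2D_l\Big)^{1/2}.$$
So this sum is bounded.

For vector fields $\psi\in C_c^\infty((0,T)\times\R^d)$ we have $\I(\nu)\ge\nu(2\dv\psi_t-|\psi_t|^2)$. By \eqref{PDE}, $P_s^*\nu_l-\mu_{l\tau}$ tends to zero on such test functions as $n\to\infty$, uniformly in $l$ and $s\le\tau$. Hence, for $c=0$ and $c=2$,
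$$\frac13\int_0^Tt^c\mu_t(2\dv\psi_t-|\psi_t|^2)\d t\le\liminf_{n\to\infty}\sum_{l<n}t_l^cD_l .$$
The supremum of the left side over $\psi$ is $\frac13\int_0^Tt^c\I(\mu_t)\d t$.
\end{proof}

A solution $(\rho,j)$ of $\partial_t\rho+\dv j=0$ with $\rho\in\C_T$ is called \emph{regular} if, for some $\theta,c>0$,
$$c\kk_\theta\le\rho,\qquad\rho+|\nn\rho|+|j|+|\nn j|\le c^{-1}\kk_\theta .$$

\begin{lem}\label{L6}
Let $\mu$ be admissible on $[0,T]$ with density $\rho$, let $\partial_t\rho+\dv j=0$, and let $\A(\rho,j)<\infty$. Then there are regular pairs $(\rho^n,j^n)$ with $\rho^n\to\mu$ in $\C_T$ and $\A(\rho^n,\pm j^n)\to\A(\rho,\pm j)<\infty$. For $t=0$ and $t=T$, moreover, $\rho_t^n\to\mu_t$ in $\W_2$, and the values of $\I$ and of $\int\mathsf g(\rho)$ converge. Here $\mathsf g$ is any given convex function with $\mathsf g(0)=0$ and $\frac12\le q\mathsf g''(q)\le2$.
\end{lem}

\begin{proof}
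By \eqref{EL}, $(|j|^2+|\nn\rho|^2)/\rho$ is integrable. Let $\chi_R:\R^d\to\R^d$ be smooth, bounded and $1$-Lipschitz, and equal to the identity on $\{|x|\le R\}$. Consider the pair
$$\kk_\theta*(\chi_R)_\#\mu_t,\qquad\kk_\theta*(\chi_R)_\#(\nn\chi_R\,j_t).$$
Extend it to $t<0$ by its initial density and zero flux, and average it over $[t-\eta,t]$. The resulting pair $(\tilde\rho,\tilde j)$ is regular. We let $\eta\downarrow0$, then $R\uparrow\infty$, and then $\theta\downarrow0$.

In each of these limits the path converges in $\C_T$, its end points converge in $\W_2$, and $(\tilde\rho,\nn\tilde\rho,\tilde j)$ converges in $L^1([0,T]\times\R^d)$. Composition with a Lipschitz function of one variable is continuous on $W^{1,1}_{\rm loc}$ \cite{MM}, so $\dv A(\tilde\rho)$ converges locally in measure. The integrands of $\A(\tilde\rho,\pm\tilde j)$ are at most
$$C(|\tilde j|^2+|\nn\tilde\rho|^2)/\tilde\rho+C|x|^2\tilde\rho .$$
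The last term converges in $L^1$. In the first two limits, $|\nn\tilde\rho|^2/\tilde\rho\le\theta^{-2}\tilde\rho$, and by Cauchy--Schwarz $|\tilde j|^2/\tilde\rho$ is at most the time average of $\kk_\theta*(\chi_R)_\#(|j|^2/\rho)$. In the third limit we use the bound $\kk_\theta*\{(|j|^2+|\nn\rho|^2)/\rho\}$, whose limit vanishes on $\{\rho=0\}$. All these bounds converge in $L^1$, so the actions converge.

For $t=0,T$, in the first two limits $\tilde\rho_t$ is uniformly bounded, satisfies $|\nn\tilde\rho_t|\le\tilde\rho_t/\theta$, has bounded second moments, and converges in $W^{1,1}$. Hence $\I$ and $\int\mathsf g$ converge. In the third limit they converge by Jensen's inequality and lower semicontinuity. A diagonal sequence has all the required properties.
\end{proof}

\section{Proofs of main results}

After proving Theorem \ref{T1}, we establish matching lower and upper bounds for the cost of a control. These imply Theorems \ref{T2} and \ref{T3}, by the relative entropy approach to large deviations described in \cite{Ma}.

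\subsection{Proof of Theorem \ref{T1}}

For symmetric $F\in C_b^\infty$, \eqref{G1} is Proposition \ref{P1} with $\ell=\infty$, and \eqref{G2}, \eqref{G3} follow from Lemma \ref{L1}. Mollification preserves symmetry, and the transition probabilities have densities. So the inequalities extend to the stated classes of $F$; for \eqref{G1} and \eqref{G2} one passes to the limit after integrating along segments. \qed

\subsection{Two-sided bounds for the cost of a control}

By a \emph{controlled system} we mean \eqref{E2} with the additional drift $u^i=\si_ih^i$. Its cost is
$$c_N=\frac1{2N}\E\sum_i\int_0^T|h_t^i|^2\d t .$$
We use Girsanov's theorem in the following form \cite{Le}. Let $\P^N$ be the law of \eqref{E2} on $[0,T]$, with any initial law $\P_0^N$. Every $\Q^N$ with $\Ent(\Q^N|\P^N)<\infty$ is the law of a controlled system such that
\begin{equation}\label{GIR}
\Ent(\Q^N|\P^N)=\Ent(\Q_0^N|\P_0^N)+Nc_N .
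\end{equation}
Conversely, the law of any controlled system satisfies \eqref{GIR} with ``$\le$''.

For $\mu\in\C_T$ with density $\rho$, let $J^0_{[0,T]}(\mu)$ be the supremum over $\varphi\in C_c^\infty([0,T]\times\R^d)$ of
$$\mu_T(\varphi_T)-\mu_0(\varphi_0)-\int_0^T\!\!\int\Big\{\rho\,\partial_t\varphi-\la\rho\<x,\nn\varphi\>+A(\rho):\nn^2\varphi+\tfrac12\<M(\rho)\nn\varphi,\nn\varphi\>\Big\}.$$
By the Riesz representation theorem, $J^0=J$ on admissible paths.

\begin{prp}\label{P5}
Consider controlled systems such that $c_N$ and $\E\mu_0^N(|\cdot|^2)$ are bounded and $\mu^N\to\mu$ in law. Then $\E J^0_{[0,T]}(\mu)\le\liminf_Nc_N$. Moreover, on an extension of the probability space there is a process $g\ge0$ with $\E\int_0^Tg^2\le C(d)\sup_Nc_N$ such that, almost surely,
\begin{equation}\label{DUH}
\W_2(\mu_t,P_{t-s}^*\mu_s)\le\int_s^t\e^{-\la(t-r)}g_r\d r,\qquad s<t\ \text{ in }[0,T]\cap T\Q .
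\end{equation}
\end{prp}

\begin{proof}
We use \eqref{ITO} and $\<\nn\varphi,\si_ih^i\>\le\frac12\<a_i\nn\varphi,\nn\varphi\>+\frac12|h^i|^2$. They show that
$$\mu^N_T(\varphi_T)-\mu^N_0(\varphi_0)-\int_0^T\Big\{\mu_t^N\big(\partial_t\varphi+\tfrac12\Delta\varphi-\la\<x,\nn\varphi\>\big)+m_t^S(\nn^2\varphi)+\tfrac12m_t^a(\nn\varphi\otimes\nn\varphi)\Big\}\d t$$
is at most $\frac1{2N}\sum_i\int_0^T|h^i|^2$, up to an error tending to $0$ in $L^1(\P)$. Take the maximum over finitely many $\varphi$, including $0$, and apply \eqref{REP} and Fatou's lemma. Monotone convergence along a countable dense family gives the first assertion.

The processes $\Theta_t^N=\int_0^te_r(\R^d)^{1/2}\d r$ are bounded in $L^2(\P;H^1(0,T))$, hence tight in $C([0,T])$. Let $F=\W_2^R(\cdot,\nu'')$. We apply It\^o's formula to $P^N_{t-r}F(X_r)$, first for mollifications of $F$. With \eqref{LIP} it gives
$$F(\mu_t^N)\le P_{t-s}^NF(\mu_s^N)+C\int_s^t\e^{-\la(t-r)}\d\Theta_r^N+\mathcal M_N,\qquad\E\mathcal M_N^2\le C/N .$$
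By Skorokhod's theorem we may assume that $(\mu^N,\Theta^N,\sup_t\mu_t^N(|\cdot|^2))$ converges a.s. along a subsequence. Let $\Theta$ be the limit of $\Theta^N$. By Proposition \ref{P4}(2), $P_{t-s}^NF(\mu_s^N)\to F(P_{t-s}^*\mu_s)$. Thus, with $g=C\Theta'$,
$$F(\mu_t)\le F(P_{t-s}^*\mu_s)+\int_s^t\e^{-\la(t-r)}g_r\d r .$$
Almost surely this holds for all $R\in\mathbb N$ and all $\nu''$ in a countable dense subset of $\PP$. Letting $\nu''\to P_{t-s}^*\mu_s$ and then $R\uparrow\infty$ proves \eqref{DUH}.
\end{proof}

\begin{prp}\label{P6}
Let $(\rho,j)$ be regular, and take any symmetric initial laws for which $\mu_0^N\to\rho_0$ strongly. Then there are symmetric controlled systems with these initial laws such that $\mu^N\to\rho$ in probability in $\C_T$, $\mu_T^N\to\rho_T$ strongly, and $\limsup_Nc_N\le\A(\rho,j)$.
\end{prp}

\begin{proof}
Let $\chi\in C_c(\R^d;[0,1])$, $B=-\la\chi x$ and
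$$w=M(\rho)^{-1}\{j+\dv A(\rho)+\la\chi x\rho\}.$$
Then $B$ and $w$ are bounded, and $\rho$ solves \eqref{SK}. Choose uniformly bounded $w^l\in C_c$ with $w^l\to w$ a.e., and use the control
$$h^i=\si_i^*w^l(t,X^i)+\la\si_i^{-1}\{1-\chi(X^i)\}X^i .$$
By Proposition \ref{P4}(2), $\mu^N$ converges to the solution $\rho^l$ of \eqref{SK} for $(B,w^l)$, and the convergence is strong at each time. By \eqref{REP},
$$\limsup_N\sqrt{2c_N}\le\Big(\int_0^T\!\!\int\<M(\rho^l)w^l,w^l\>\Big)^{1/2}+C\Big(\int_0^T\!\!\int(1-\chi)^2|x|^2\rho^l\Big)^{1/2}.$$
By Proposition \ref{P4}(1), $\rho^l\to\rho$ in $L^p$. The convergence holds in $L^1$ by Scheff\'e's lemma, and then in $\C_T$ by the equation. By \eqref{TAIL} it also holds in $\W_2$ at each time. So as $l\to\infty$ and then $\chi\uparrow1$, the right side tends to $\sqrt{2\A(\rho,j)}$. A diagonal choice of $\chi$ and $l$ finishes the proof.
\end{proof}

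\subsection{Proof of Theorem \ref{T2}}

Let $\mathcal R(\mu)=\Ent(\mu_0|\nu)+J_{[0,T]}(\mu)$ and $\P_0^N=\nu^{\otimes N}$.

(a) \emph{If $\Ent(\Q^N|\P^N)=O(N)$, then $\mu^N$ is tight under $\Q^N$, and along any subsequence converging in law to $\mu$,}
\begin{equation}\label{LI}
\E\mathcal R(\mu)\le\liminf_NN^{-1}\Ent(\Q^N|\P^N).
\end{equation}
The entropy inequality bounds $\E\mu_0^N(|\cdot|^2)$, so tightness follows from \eqref{GIR} and Proposition \ref{P3}. Next we apply the entropy inequality to $N\max_{l\le n}\{\mu_0^N(\psi_l)-\log\nu(\e^{\psi_l})\}$, where $\psi_l\in C_b$. Letting $N\to\infty$ and then $n\to\infty$ gives
$$\E\,\Ent(\mu_0|\nu)\le\liminf_NN^{-1}\Ent(\Q_0^N|\nu^{\otimes N}).$$
In particular $H(\mu_0)<\infty$ a.s. By \eqref{DUH} and Lemma \ref{L5}, $\mu$ is a.s. admissible. Now \eqref{LI} follows from \eqref{GIR} and Proposition \ref{P5}.

(b) \emph{If $\mathcal R(\mu)<\infty$, there are $\Q^N$ under which $\mu^N\to\mu$ in probability, with}
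$$\limsup_NN^{-1}\Ent(\Q^N|\P^N)\le\mathcal R(\mu).$$
Take $j$ with $\A(\rho,j)$ close to $J_{[0,T]}(\mu)$, and regular pairs $(\rho^n,j^n)$ as in Lemma \ref{L6} with $\mathsf g(q)=q\log q$. Since $v$ is continuous with quadratic growth, $\Ent(\rho_0^n|\nu)\to\Ent(\mu_0|\nu)$. We apply Proposition \ref{P6} with the initial laws $(\rho_0^n)^{\otimes N}$, use \eqref{GIR}, and take a diagonal sequence.

(c) \emph{Conclusion.} For a closed set $D$, let $\Q^N=\P^N(\cdot|\mu^N\in D)$, which has relative entropy $-\log\P^N(\mu^N\in D)$. Every limit of $\mu^N$ lies in $D$, so (a) gives the upper bound. For an open set $O$ and $\mu\in O$, take $\Q^N$ from (b). Then $\Q^N(\mu^N\in O)\to1$, and the lower bound follows from
$$-\log\P^N(\mu^N\in O)\le\frac{\Ent(\Q^N|\P^N)+\log2}{\Q^N(\mu^N\in O)} .$$
Finally, let $\mathcal R(\mu^{(l)})\le c$ for $l\ge1$. By (b) there are $N_l\uparrow\infty$ and laws $\Q^{N_l}$ with relative entropy at most $(c+1/l)N_l$, under which $\mu^{N_l}$ is within distance $1/l$ of $\mu^{(l)}$ with probability at least $1-1/l$. By (a), a subsequence of $\mu^{(l)}$ converges to a path with $\mathcal R\le c$. So $\mathcal R$ is good. \qed

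\subsection{Proof of Theorem \ref{T3}}

(a) \emph{The typical state.} By \eqref{S1}, $P_t^*$ is a strict contraction of $\PP_2$ for large $t$. So the semigroup has a unique fixed point $\mu_\infty$. Let $\mathscr L^N$ be the generator of \eqref{E2} and $\Sigma=\sum_i|x_i|^2$. By \eqref{ITO}, $\mathscr L^N\e^{\la\Sigma/4}\le\frac\la4(CN-\la\Sigma)\e^{\la\Sigma/4}$. Hence
\begin{equation}\label{EXP}
\pi^N(\e^{\la\Sigma/4})\le\e^{CN}.
\end{equation}
Let $F=\W_2(\cdot,\mu_\infty)$, and choose configurations $y^N$ with $F(y^N)\to0$. By invariance and \eqref{G1},
$$\pi^N(F)\le P_t^NF(y^N)+C\e^{-\la t}\{\pi^N(F)+F(y^N)\}.$$
Since $P_t^NF(y^N)\to0$ by Proposition \ref{P4}, taking $t$ large gives $\pi^N(F)\to0$. By \eqref{EXP}, $F^2$ is uniformly integrable. Thus under $\pi^N$ the empirical measure converges strongly to $\mu_\infty$.

(b) \emph{Lower bound for the entropy.} Let $Q^N$ be laws on $(\R^d)^N$ with $\Ent(Q^N|\pi^N)=O(N)$. We weight the stationary process on $(-\infty,0]$ by $\frac{\d Q^N}{\d\pi^N}(X_0)$. By \eqref{GIR}, on each interval $[-T,0]$ the result is a controlled system with $Nc_N\le\Ent(Q^N|\pi^N)$. It is a Doob transform, so the control does not depend on $T$. All its time marginals have entropy $O(N)$ relative to $\pi^N$. By \eqref{EXP}, $\E\mu_t^N(|\cdot|^2)$ is therefore bounded in $N$ and $t$.

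We apply Propositions \ref{P3} and \ref{P5} for all $T\in\mathbb N$ along a diagonal subsequence. We obtain a random path $\mu$ on $(-\infty,0]$, and $g\in L^2(-\infty,0)$ a.s., such that \eqref{DUH} holds at rational times and
$$\E\sup_TJ^0_{[-T,0]}(\mu)\le\liminf_NN^{-1}\Ent(Q^N|\pi^N).$$
Since $\E\W_2(\mu_s,\mu_\infty)$ is bounded, letting $s\to-\infty$ in \eqref{DUH} and using \eqref{S1} gives
$$\W_2(\mu_t,\mu_\infty)\le\int_{-\infty}^t\e^{-\la(t-r)}g_r\d r .$$
This extends to all $t\le0$ by lower semicontinuity. The right side is bounded and tends to $0$ as $t\to-\infty$. Lemma \ref{L5} on the intervals $[-l-2,-l]$, $l=0,1,\dots$, now shows that $\mu$ is admissible. Therefore the empirical measure is tight under $Q^N$, and its limit $\mu_0$ satisfies
\begin{equation}\label{LI2}
\E\V(\mu_0)\le\liminf_NN^{-1}\Ent(Q^N|\pi^N).
\end{equation}

(c) \emph{Upper bound for the entropy.} For $\nu\in\PP_2$, let $\bar\V(\nu)$ be the infimum of $\limsup_NN^{-1}\Ent(Q^N|\pi^N)$ over symmetric $Q^N$ under which the empirical measure converges strongly to $\nu$. By diagonal arguments, the infimum is attained and $\bar\V$ is lower semicontinuous for $\W_2$. By (a), $\bar\V(\mu_\infty)=0$. We first prove that
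\begin{equation}\label{STEP}
\bar\V(P_\tau^*\nu')\le\bar\V(\nu)+C\tau^{-1}\W_2(\nu,\nu')^2,\qquad\tau>0 .
\end{equation}
Let $\bar P_\tau(x,\cdot)$ be the symmetrized transition kernel of \eqref{E2}, and let $\mu_x$ be the empirical measure of $x$. By \eqref{G3},
$$\Ent\big(\bar P_\tau(y,\cdot)\big|\bar P_\tau(x,\cdot)\big)\le CN\tau^{-1}\W_2(\mu_x,\mu_y)^2 .$$
We compare $Q^N(\d x)\bar P_\tau(y,\d z)$ with $\pi^N(\d x)\bar P_\tau(x,\d z)$ and project on $z$. This gives
$$\Ent\big(\bar P_\tau(y,\cdot)\big|\pi^N\big)\le\Ent(Q^N|\pi^N)+\frac{CN}\tau\int\W_2(\mu_x,\mu_y)^2Q^N(\d x).$$
Taking $y=y^N$ with $\mu_{y^N}\to\nu'$ in $\W_2$, and using Proposition \ref{P4}(2), we get \eqref{STEP}.

Let $\nu\in\PP_2$ have a bounded density, let $\tau\le1$, and put $\tau_l=2^{-l}\tau$. By \eqref{STEP},
$$\bar\V(P_\tau^*\nu)\le\frac{C\W_2(\mu_\infty,\nu)^2}\tau,\qquad \bar\V(P_{\tau_{l+1}}^*\nu)\le\bar\V(P_{\tau_l}^*\nu)+\frac{C\W_2(P_{\tau_l}^*\nu,\nu)^2}{\tau_{l+1}} .$$
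We sum over $l$, using \eqref{S3} and lower semicontinuity:
\begin{equation}\label{NEAR}
\bar\V(\nu)\le C\tau^{-1}\W_2(\nu,\mu_\infty)^2+C\tau\{1+\I(\nu)+\nu(|\cdot|^2)\}=:E_\tau(\nu).
\end{equation}
For a regular pair, Proposition \ref{P6}, \eqref{GIR} and the invariance of $\pi^N$ imply $\bar\V(\rho_T)\le\bar\V(\rho_0)+\A(\rho,j)$. By \eqref{NEAR} and Lemma \ref{L6}, every admissible path therefore satisfies
$$\bar\V(\mu_0)\le E_\tau(\mu_{-T})+J_{[-T,0]}(\mu).$$
For a path as in the definition of $\V$, choose $T\to\infty$ such that $\I(\mu_{-T})$ stays bounded, and then let $\tau\downarrow0$. This shows that $\bar\V\le\V$. Together with \eqref{LI2}, step (c) in the proof of Theorem \ref{T2} now proves part (1).

(d) \emph{The isotropic case.} The estimate \eqref{LE} characterizes $\Phi_f$, and $\kk$ and $\Gamma_1$ are radial. So the symmetric matrix $A(q)$ commutes with $SO(d)$, and equals $\mathsf p(q)I$. Also $M(q)=qI$, and $q\mathsf f''=2\mathsf p'\in[\frac12,2]$. For a regular pair,
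$$\A(\rho,j)-\A(\rho,-j)=2\int_0^T\!\!\int\Big\<j,\frac{\nn\mathsf p(\rho)}\rho+\la x\Big\>=\mathcal F(\rho_T)-\mathcal F(\rho_0).$$
By Lemma \ref{L6}, every admissible pair with finite action satisfies
\begin{equation}\label{REV}
\A(\rho,j)+\mathcal F(\mu_0)=\A(\rho,-j)+\mathcal F(\mu_T).
\end{equation}
Note that $\A(\rho,-j)$ is the action of the time-reversed pair.

Let $\mathcal F(\nu)<\infty$, so that $H(\nu)<\infty$. By Lemma \ref{L5} with $g=0$, the path $P_t^*\nu$ is admissible on $[0,\infty)$. It has zero action and tends to $\mu_\infty$ in $\W_2$. By \eqref{REV}, its reversal over $[0,T]$ has action $\mathcal F(\nu)-\mathcal F(P_T^*\nu)$. Since $\mathcal F$ is lower semicontinuous, we get $\mathcal F(\mu_\infty)<\infty$ and $\V(\nu)\le\mathcal F(\nu)-\mathcal F(\mu_\infty)$.

Conversely, let $\mu$ be a path of finite action in the definition of $\V(\nu)$. By \eqref{REV}, $J_{[-T,0]}(\mu)+\mathcal F(\mu_{-T})\ge\mathcal F(\nu)$. Choose $T\to\infty$ with $\I(\mu_{-T})$ bounded. The square roots of the densities are then bounded in $H^1$, and $\mu_{-T}\to\mu_\infty$ in $\W_2$. Hence the densities converge in $L^1\cap L^s$ for some $s>1$, their second moments converge, and $\mathcal F(\mu_{-T})\to\mathcal F(\mu_\infty)$. So $\V(\nu)\ge\mathcal F(\nu)-\mathcal F(\mu_\infty)$, and part (2) is proved. \qed

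\end{document}
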